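\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\F}{\mathbf F}
\newcommand{\HH}{\mathbf H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
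\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Meeting in the middle]{Meeting in the middle: from expander graphs to an analogue of Washington's theorem for modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $f$ be a newform of weight two and let $\ell$ be $2$ or $3$. We prove that, for $p$ in a set of primes of density one, every non-zero central value of $f$ twisted by a character of $\ell$-power conductor is a $p$-adic unit. For every $p\ne\ell$ the valuations of these values are bounded. As a consequence, for a non-CM elliptic curve over $\Q$, an abelian field $F$ and a density one set of $p$, the $p$-part of the Tate--Shafarevich group is constant in the tower $F(\mu_{\ell^n})$ from a layer independent of $p$. These are analogues of theorems of Washington and Horie on class numbers. For $\ell\ge5$ we obtain the statement on $L$-values for at least one tame twist of each sign. The main step is that the modular symbols of the single denominator $\ell^n$ span a subgroup of bounded index in the homology of a modular curve. We deduce this from the expansion theorem of Bourgain and Varj\'u, applied to the midpoints of the geodesics.
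\end{abstract}
\maketitle

\section{Introduction}
\subsection{The results}
Let $\ell$ and $p$ be distinct primes. Washington proved that the $p$-part of the class number is bounded in the cyclotomic $\Z_\ell$-extension of an abelian field, first for $\ell=2,3$ \cite{Was75} and then for all $\ell$ \cite{Was78}. The analytic content of his theorem is that $L(0,\psi\chi)$ is a $p$-adic unit for almost all $\chi$ of $\ell$-power conductor with $\psi\chi$ odd. The same is expected of the twisted central values of a modular form, when $p$ is not an Eisenstein prime. In weight two, we prove this for $\ell=2,3$ and a set of $p$ of density one.

Let $f=\sum a_me(mz)$ be a newform of weight two on $\Gamma_1(N)$, with coefficient field $K_f$. Fix periods $\Omega^\pm$ for which the modular symbols of $f$ are integers of $K_f$; see (I1) below. For a primitive Dirichlet character $\chi$ of sign $\chi(-1)=\pm1$, with Gauss sum $\tau(\chi)$, put
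\[
\cL(\chi)=\frac{\tau(\chi)\,L(f,\bar\chi,1)}{\Omega^\pm},\qquad L(f,\bar\chi,s)=\sum_{m\ge1}a_m\bar\chi(m)m^{-s}.
\]
This is an algebraic integer. The splitting of $p$ in $\Q(\mu_{\ell^\infty})$ is measured by
\[
\nu(p)=\ord_\ell\bigl(p^{2(\ell-1)}-1\bigr),
\]
which equals $\ord_\ell(p^2-1)$ for $\ell=2,3$.

\begin{thm}\label{thm:main}
Let $\ell\in\{2,3\}$. For every $s\ge1$ there is an integer $B_s\ge1$, depending only on $f$, $\Omega^\pm$, $\ell$ and $s$, such that
\[
v(\cL(\chi))\le v(B_s)
\]
for every prime $p\ne\ell$ with $\nu(p)\le s$, every valuation $v$ of $\Qbar$ above $p$, and every $\chi$ of $\ell$-power conductor with $\cL(\chi)\ne0$. In particular:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item for $p$ outside a set of density zero, all the non-zero $\cL(\chi)$ are units at all places above $p$;
\item for every $p\ne\ell$, the valuations of the non-zero $\cL(\chi)$ at the places above $p$ are bounded.
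\end{enumerate}
\end{thm}

For instance, only finitely many primes $p\equiv\pm3\pmod 8$ divide the norm of some non-zero $\cL(\chi)$ with $\chi$ of $2$-power conductor. Only finitely many $\cL(\chi)$ are zero; this is a theorem of Rohrlich \cite{Roh84,Roh88}, and for $\ell=2,3$ it also follows from our proof. Kato's Euler system turns Theorem~\ref{thm:main} into a statement on Selmer groups.

\begin{thm}\label{thm:selmer}
Let $E/\Q$ be an elliptic curve without complex multiplication, $F$ an abelian number field, $\ell\in\{2,3\}$ and $F_n=F(\mu_{\ell^n})$. There are an integer $n_0$ and a set $\mathcal P$ of primes of density one such that the restriction maps
\[
\Sel_{p^\infty}(E/F_{n_0})\to\Sel_{p^\infty}(E/F_n),\qquad \Sha(E/F_{n_0})[p^\infty]\to\Sha(E/F_n)[p^\infty]
\]
are isomorphisms for all $p\in\mathcal P$ and all $n\ge n_0$. For each $s$, the set $\mathcal P$ contains all but finitely many of the primes with $\nu(p)\le s$.
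\end{thm}

For an arbitrary prime $\ell$ we have the following statement. A character of $\ell$-power conductor is uniquely the product of a tame and a wild character (\S\ref{ss:conv}).

\begin{thm}\label{thm:general}
Let $\ell$ be any prime, and fix a sign.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item For every $s\ge1$ there are positive integers $B_s$ and $n_s$ with the following property. Let $v$ be a valuation above a prime $p\neq\ell$ with $\nu(p)\le s$, and let $\chi$ be a wild character of conductor $\ell^n$, $n\ge n_s$. Then $v(\cL(\omega\chi))\le v(B_s)$ for some tame character $\omega$ of the given sign.
\item There are positive integers $B$ and $n'$ with the following property. For every $n\ge n'$ and every valuation $v$ above a prime $p\nmid B$, some character $\chi$ of conductor $\ell^n$ and of the given sign has $v(\cL(\chi))=0$.
\end{enumerate}
\end{thm}

For $\ell=2,3$ there is exactly one tame character of each sign, so Theorem~\ref{thm:main} follows from part (1). All these results rest on a theorem about modular curves.

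\begin{thm}\label{thm:index}
Let $\ell$ be a prime, $M$ a positive multiple of $\ell$, $k=\ord_\ell M$, and $a_0$ an integer prime to $\ell$. For $n\ge k$ let $H_n\subset H_1(X_1(M),\Z)$ be the subgroup generated by the paths from $a/\ell^n$ to $a'/\ell^n$, where $a\equiv a'\equiv a_0\pmod{\ell^k}$. There is a constant $C$, depending only on $M$, such that $H_n$ has index at most $C$ whenever $\ell^n\ge C$.
\end{thm}

These paths are closed, since $a\equiv a'$ modulo $\gcd(\ell^n,M)$.

\begin{rem}[On the hypotheses]
(a) The level $N$ may be divisible by $\ell$ or by $p$, and the nebentypus is arbitrary. There is no ordinarity assumption. Complex multiplication is excluded only in Theorem~\ref{thm:selmer}, where we use a large Galois image.

(b) Another choice of periods changes $B_s$ by a fixed factor. So the normalization affects only finitely many primes $p$.

(c) We do not prove the full expected analogue of Washington's theorem. For $\ell\ge5$ we cannot prescribe the tame character, and for the exceptional primes $p$ we obtain bounded valuations rather than units. See Remark~\ref{rem:not}.
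\end{rem}

\subsection{The idea}
Put $q=\ell^n$. If $H_n$ has large index, it is killed by a non-trivial unitary character of the homology which is very close to the trivial one. Such a character comes from a small harmonic differential $du$, and $u(a/q)$ is then constant modulo $1$.

The geodesic from $i\infty$ to $a/q$ has the midpoint $z_a=(a+i)/q$. We study the function $G(a)=e(u(z_a))$. If $a$ is replaced by $a+M$, the midpoint moves a bounded distance, so $G$ hardly changes. Seen from its other end, the same geodesic is parametrized by the inverse of $a$ modulo $q$. Since $u$ has the same value modulo $1$ at all the endpoints, $G$ also hardly changes when this inverse is increased by $M$. The two operations generate an expander graph. Hence $G$ is close to a constant, and the mean square of $u(z_{a+jM})-u(z_a)$ is bounded independently of $j$, as long as this difference is too small to wrap around the circle. By Parseval's identity and Rankin's theorem, however, the average of this mean square over $j\le J$ grows like $\log J$. This contradiction proves Theorem~\ref{thm:index}.

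To pass to $L$-values we take traces, as Washington does. Divisibility of one value $\cL(\chi)$ implies divisibility of the symbols of denominator $q$ of an auxiliary cusp form. This form belongs to a finite list which depends on a bound for $\nu(p)$, but not on $p$ or $n$.

\subsection{Antecedents}
The trace argument is from \cite{Was75,Was78}; see also Sinnott \cite{Sin87}. Statements that are uniform in the primes $p$ of bounded splitting were proved for class numbers by Horie \cite{Hor02,Hor05}. Analogues of Washington's theorem are known in other towers: anticyclotomic ones, by Vatsal \cite{Vat03}, and those attached to a split prime of the field of complex multiplication, by Lamplugh \cite{Lam15}.

The use of generators of the homology to find a twist that is non-zero modulo $p$ goes back to Stevens and to Ash and Stevens \cite{AS86}. The closest earlier work is that of Kim and Sun \cite{KS}; see also Kwon \cite{Kwo21} for Bianchi forms. They introduce subgroups like $H_n$, show by analytic methods that they have finite index, and deduce non-vanishing modulo the primes that do not divide the index. The new point in Theorem~\ref{thm:index} is that the index is bounded as $n$ grows, so that one prime $p$ works at all large levels. The distribution of modular symbols modulo $p$ on average over the denominator was determined in \cite{LS19,CN22}.

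The case $p=\ell$ is Greenberg's conjecture on the $\mu$-invariant. Chakravarthy \cite{Cha24} bounded $\mu$ by comparing $p$ with the archimedean size of the symbols. The conjecture is now known for each elliptic curve over $\Q$ at all large $p$ \cite{Gr26}, and there are extensions to newforms \cite{PT26}. For $p\ne\ell$, non-vanishing at one level says nothing about the next, and the symbols eventually become much larger than $p$. Their size alone then gives a logarithmic bound (Proposition~\ref{prop:log}).

Expansion in $\SL_2$ has been used to separate the two halves of a continued fraction in work on Zaremba's conjecture, in particular by Moshchevitin, Murphy and Shkredov \cite{MMS22}. Our use of the two unipotent operations is of the same kind.

\subsection{Organization}
The results that we quote are collected in Section~\ref{sec:inputs}. Theorem~\ref{thm:index} is proved in Section~\ref{sec:mid}, and applied to the auxiliary forms in Section~\ref{sec:aux}. Section~\ref{sec:proof} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:general}, and Section~\ref{sec:selmer} that of Theorem~\ref{thm:selmer}.

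\subsection{Conventions}\label{ss:conv}
We write $e(z)=\exp(2\pi iz)$ and view $\Qbar$ inside $\CC$, with ring of integers $\Zbar$. A valuation $v$ above $p$ has $v(p)=1$ and $v(0)=\infty$. The hyperbolic distance on the upper half plane $\HH$ is $\dist$. For a cusp form $h=\sum b_me(mz)$ of weight two we put
\[
I_h(z)=2\pi i\int_{i\infty}^zh(w)\,dw\qquad(z\in\HH\cup\mathbf P^1(\Q)).
\]
On $\HH$ this is $\sum b_me(mz)/m$. We decompose $\Z_\ell^\times=\Delta\times U$, where $\Delta$ is the torsion subgroup and $U=1+2\ell\Z_\ell$. A character is \emph{tame} if it is trivial on $U$, and \emph{wild} if it is trivial on $\Delta$. Dirichlet characters are primitive unless a modulus is specified.

\section{Results used}\label{sec:inputs}
\begin{enumerate}[label=\textup{(I\arabic*)},leftmargin=3em]
\item \emph{Modular symbols.} \cite{Man72,Shi77,MTT86}: there are $\Omega^\pm\in\CC^\times$ such that
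\[
[x]^\pm=\frac{I_f(x)\pm I_f(-x)}{2\Omega^\pm}
\]
is an integer of $K_f$ for all $x\in\Q$. For $\chi$ of conductor $q$ and sign $\pm$, one has $\cL(\chi)=\sum_{a\bmod q}\chi(a)[a/q]^\pm$. Each $[a/q]^\pm$ is a sum of $O(\log 2q)$ terms from a fixed finite set of integers of $K_f$. Every class in $H_1(X_1(M),\Z)$ is represented by a path between two cusps. The map sending $h$ to the periods of $\operatorname{Re}(2\pi i\,h\,dz)$ is an $\R$-linear isomorphism from $S_2(\Gamma_1(M))$ to $\Hom(H_1(X_1(M),\Z),\R)$.

\item \emph{Mean square of coefficients.} \cite{Ran39}: for $h=\sum b_me(mz)$ in $S_2(\Gamma_1(M))$, the quantity $X^{-2}\sum_{m\le X}|b_m|^2$ tends, as $X\to\infty$, to a fixed positive multiple of the Petersson product $\langle h,h\rangle$.

\item \emph{Expansion.} \cite[Theorem 1]{BV12}, which extends \cite{BG08}: if a finite symmetric subset of $\SL_2(\Z)$ generates a Zariski dense subgroup $\Lambda$, the Cayley graphs of the images of $\Lambda$ in the groups $\SL_2(\Z/q\Z)$, $q\ge1$, form a family of expanders. We apply this to the Zariski dense group $\Lambda$ generated by
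\[
T=\begin{pmatrix}1&M\\0&1\end{pmatrix},\qquad S=\begin{pmatrix}1&0\\M&1\end{pmatrix}.
\]
It gives a constant $\kappa=\kappa(M)$ with the following property. If $\Lambda$ acts transitively on a set $A$ through its image in some $\SL_2(\Z/q\Z)$, and $G\colon A\to\CC$ has mean value $G_0$, then
\begin{equation}\label{eq:poincare}
\|G-G_0\|_A\le\kappa\max\bigl(\|G\circ T-G\|_A,\ \|G\circ S-G\|_A\bigr).
\end{equation}
Here $\|\cdot\|_A$ is the $L^2$ norm for the uniform probability measure. For the image of $\Lambda$ itself this is the spectral gap, and the general case follows by pulling $G$ back to that group.

\item \emph{Self-twists.} \cite[\S4]{Rib77}: if $\psi$ is a non-trivial Dirichlet character with $\psi(r)a_r=a_r$ for almost all primes $r$, then $\psi$ is the character of an imaginary quadratic field. In particular $\psi$ is odd.

\item \emph{Kato's Euler system.} \cite[(8.1.3), Proposition 8.12, Theorems 6.6(1) and 9.7]{Kat04}: let $E/\Q$ have conductor $N$, N\'eron differential $\omega_E$ and periods $\Omega_E^\pm$. Fix a sign, a positive multiple $R$ of $N$, and an integer $c>1$ with $c\equiv1\pmod{6R}$. There is $r_E\in\Q^\times$ such that, for all but finitely many $p$, there is an Euler system of classes $z_m\in H^1(\Q(\mu_m),T_pE)$, for $m$ prime to $c$, with the following property. If $\xi$ has the given sign and its conductor $m$ divides a power of $R$, then
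\begin{equation}\label{eq:kato}
\sum_{a\in(\Z/m\Z)^\times}\xi(a)\,\sigma_a\exp^*(z_m)=r_E\,\bigl(c-\bar\xi(c)\bigr)^2\,\frac{L_{Rp}(E,\xi,1)}{\Omega_E^\pm}\;\omega_E .
\end{equation}
The subscript indicates that the Euler factors at the primes dividing $Rp$ are omitted.

\item \emph{Bounds for Selmer groups.} Let $p\ge5$ be such that $G_\Q\to\mathrm{GL}(T_pE)$ is surjective. If $E$ has no complex multiplication this excludes finitely many $p$ \cite{Ser72}. Let $\xi$ be as in (I5), of order and conductor prime to $p$, and put $\cO=\Z_p[\xi]$ and $T_\xi=T_pE\otimes\cO(\xi)$. Twisting gives an Euler system for $T_\xi$ \cite[\S2.4]{Rub00}. Its bottom class $z_\xi$ restricts to $\sum_a\xi(a)\sigma_az_m$ over $\Q(\mu_m)$. If $z_\xi$ generates the free $\cO$-module $H^1(\Q_p,T_\xi)/H^1_f(\Q_p,T_\xi)$ of rank one, then the Selmer group of $E[p^\infty]\otimes\cO(\xi^{-1})$ over $\Q$ is zero \cite[Theorem 2.2.10]{Rub00}. The hypotheses of that theorem hold, and its error terms vanish, because the image of $G_{\Q^{\mathrm{ab}}}$ is $\SL_2(\Z_p)$. We also use \cite[Corollary 14.3]{Kat04}: for a fixed character $\xi$ of an abelian field with $L(E,\xi,1)\ne0$, the $\xi$-part of the full Selmer group is finite. Its $p$-primary part is therefore zero for all but finitely many $p$.
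\end{enumerate}
The last two items are needed only in Section~\ref{sec:selmer}.

\section{Midpoints}\label{sec:mid}
Let $\ell$, $M$, $k$ and $a_0$ be as in Theorem~\ref{thm:index}, and let $q=\ell^n$ with $n\ge k$. Put
\[
A=\{a\in\Z/q\Z:\ a\equiv a_0\bmod \ell^k\}.
\]
The group $\Lambda$ of (I3) acts on $A$ by fractional linear transformations:
\[
Ta=a+M,\qquad Sa=a(1+Ma)^{-1}.
\]
The action is transitive, since $T$ alone is transitive. For an integer $a$ we write $z_a=(a+i)/q$.

\begin{lem}\label{lem:mid}
Let $a,a'$ be integers prime to $\ell$ with $a'(1+Ma)\equiv a\pmod q$. There is $\gamma\in\Gamma_1(M)$ such that $\gamma(a/q)=a'/q$ and $\dist(\gamma z_a,z_{a'})\le M$.
\end{lem}
\begin{proof}
Choose $d$ with $ad\equiv1\pmod q$. Then $a'(d+M)\equiv a'd(1+Ma)\equiv1\pmod q$. So $\SL_2(\Z)$ contains matrices
\[
g=\begin{pmatrix}a&b\\q&d\end{pmatrix},\qquad g'=\begin{pmatrix}a'&b'\\q&d+M\end{pmatrix}.
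\]
Put $\gamma=g'g^{-1}$. Its bottom row is $(-Mq,\,1+Ma)$, so it belongs to $\Gamma_1(M)$. It maps $g\infty=a/q$ to $g'\infty=a'/q$. The formula $gz=a/q-1/(q(qz+d))$, and the same formula for $g'$, give
\[
\gamma z_a=g'\Bigl(\frac{-d+i}{q}\Bigr),\qquad z_{a'}=g'\Bigl(\frac{-d-M+i}{q}\Bigr).
\]
The two arguments of $g'$ are joined by a horizontal segment of hyperbolic length $M$.
\end{proof}

On $S_2(\Gamma_1(M))$ we use the norm $|h|=\sup_{z}2\pi\operatorname{Im}(z)|h(z)|$. Given $h=\sum b_me(mz)$, put $u=\operatorname{Re}I_h$. This function has period $1$, and
\begin{equation}\label{eq:lip}
|u(z)-u(z')|\le|h|\dist(z,z')\qquad(z,z'\in\HH).
\end{equation}
For $j\ge1$ and $x\in\R/\Z$ put
\[
D_j(x)=u\Bigl(x+\frac{jM+i}{q}\Bigr)-u\Bigl(x+\frac iq\Bigr).
\]

\begin{defn}
The form $h$ is \emph{integral on $A$} if $u(a/q)-u(a'/q)\in\Z$ for all $a,a'\in A$.
\end{defn}

\begin{prop}\label{prop:upper}
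If $h$ is integral on $A$ and $jM|h|\le1/2$, then
\[
\int_0^1D_j(x)^2\,dx\le(\pi\kappa+2)^2M^2|h|^2 .
\]
\end{prop}
\begin{proof}
Define $G\colon A\to\CC$ by $G(a)=e(u(z_a))$. By \eqref{eq:lip}, $|G(Ta)-G(a)|\le2\pi M|h|$.

Let $a'$ represent $Sa$, and take $\gamma$ from Lemma~\ref{lem:mid}. The differential $h\,dz$ is invariant under $\gamma$, so $u(\gamma z)-u(z)$ is independent of $z\in\HH\cup\mathbf P^1(\Q)$. At $z=a/q$ it equals $u(a'/q)-u(a/q)$, which is an integer. Hence $G(a)=e(u(\gamma z_a))$. Now \eqref{eq:lip} and Lemma~\ref{lem:mid} give $|G(Sa)-G(a)|\le2\pi M|h|$.

By \eqref{eq:poincare}, $G$ is within $2\pi\kappa M|h|$ of a constant in the norm $\|\cdot\|_A$. The same holds for $G\circ T^j$, with the same constant. Therefore
\[
\|G\circ T^j-G\|_A\le4\pi\kappa M|h| .
\]
We have $|G(T^ja)-G(a)|=|e(D_j(a/q))-1|$. Moreover $|D_j|\le jM|h|\le1/2$ by \eqref{eq:lip}, and $|e(y)-1|\ge4|y|$ for $|y|\le1/2$. So the function $a\mapsto D_j(a/q)$ has norm at most $\pi\kappa M|h|$.

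The points $a/q$ with $a\in A$ cut $\R/\Z$ into equal arcs of length $\ell^k/q\le M/q$. By \eqref{eq:lip}, $D_j$ varies by at most $2M|h|$ on each arc. The triangle inequality in $L^2(\R/\Z)$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:lower}
For every $V>0$ there are $J$ and $q_0$, depending only on $V$ and $M$, such that
\[
\frac1J\sum_{j=1}^J\int_0^1D_j(x)^2\,dx\ge V|h|^2
\]
for all $q\ge q_0$ and all $h\in S_2(\Gamma_1(M))$.
\end{lem}
\begin{proof}
Parseval's identity gives
\[
\int_0^1D_j(x)^2\,dx=\frac12\sum_{m\ge1}\frac{|b_m|^2}{m^2}\exp(-4\pi m/q)\,\bigl|e(jMm/q)-1\bigr|^2 .
\]
If $1/J\le\alpha\le1/2$, then $|\sum_{j\le J}e(j\alpha)|\le1/(2\alpha)\le J/2$. The mean of $|e(j\alpha)-1|^2$ over $j\le J$ is then at least $1$. Taking $\alpha=Mm/q$, we see that the left-hand side in the lemma is at least
\begin{equation}\label{eq:window}
\frac{\exp(-2\pi)}2\sum_{q/(JM)<m\le q/(2M)}\frac{|b_m|^2}{m^2}.
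\end{equation}
By (I2), the Hermitian forms $X^{-2}\sum_{X/2<m\le X}|b_m|^2$ converge to a positive definite form. The space has finite dimension, so there are $c_0>0$ and $X_0$ such that
\[
\sum_{X/2<m\le X}\frac{|b_m|^2}{m^2}\ge c_0|h|^2
\]
for all $X\ge X_0$ and all $h$. Take $J=2^{L+1}$ and $q_0=JMX_0$. The range in \eqref{eq:window} consists of $L$ such dyadic intervals, so \eqref{eq:window} is at least $\frac12\exp(-2\pi)c_0L|h|^2$. It remains to choose $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Take $J$ and $q_0$ from Lemma~\ref{lem:lower} with $V=2(\pi\kappa+2)^2M^2$. Put $\delta=1/(2JM)$ and let $q\ge q_0$. If $h$ is integral on $A$ and $|h|\le\delta$, Proposition~\ref{prop:upper} applies to every $j\le J$. Comparing with Lemma~\ref{lem:lower}, we get $h=0$.

Write $H=H_1(X_1(M),\Z)$. By (I1), the compact torus $\Hom(H,\R/\Z)$ is the quotient of $S_2(\Gamma_1(M))$ by a lattice. We give it the metric induced by $|\cdot|$. Its subgroup $\Hom(H/H_n,\R/\Z)$ consists of the classes of the forms that are integral on $A$. We have just shown that distinct points of this subgroup are at distance more than $\delta$. By compactness, their number is bounded in terms of $M$ and $\delta$. Hence $H/H_n$ is finite, of order bounded in terms of $M$.
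\end{proof}

\section{The auxiliary symbols}\label{sec:aux}
Fix a prime $\ell$, a sign $\pm$, an integer $t\ge1$ and a function $w\colon\Z/\ell^t\Z\to\Zbar$. Put
\[
\Psi_w(x)=\sum_{b\bmod\ell^t}w(b)\Bigl[x+\frac b{\ell^t}\Bigr]^\pm,\qquad
\hat w(m)=\sum_{b\bmod\ell^t}w(b)\,e(mb/\ell^t).
\]

\begin{prop}\label{prop:aux}
Assume that for some $m\ge1$ we have $a_m\ne0$ and $(\hat w(m),\hat w(-m))\ne(0,0)$. Then there are positive integers $B_w$ and $n_w$ such that, for every $n\ge n_w$, the ideal of $\Zbar$ generated by the numbers $\Psi_w(a/\ell^n)$ with $a\equiv1\pmod{\ell^t}$ contains $B_w$.
\end{prop}
\begin{proof}
Put $M=N\ell^{2t}$. The translates $f(z+b/\ell^t)$ belong to $S_2(\Gamma_1(M))$, and this space is stable under complex conjugation of the Fourier coefficients. So it contains
\[
h_1=\sum_m a_m\hat w(m)\,e(mz),\qquad h_2=\sum_m\overline{a_m\hat w(-m)}\,e(mz).
\]
By assumption $h_1$ and $h_2$ are not both zero. The definitions give
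\[
2\Omega^\pm\Psi_w(x)=I_{h_1}(x)\pm\overline{I_{h_2}(x)} .
\]
Put $\Psi_w(\infty)=0$. Then there is a homomorphism $\Phi\colon H_1(X_1(M),\Z)\to\Zbar$ which sends a closed path from a cusp $x$ to a cusp $y$ to $\Psi_w(y)-\Psi_w(x)$. It is the period map of the sum of a holomorphic and an antiholomorphic differential, which are not both zero. By the Hodge decomposition, $\Phi\ne0$. Fix a class $\beta$ with $\Phi(\beta)\ne0$.

Apply Theorem~\ref{thm:index} with $a_0=1$. It gives an integer $C'\ge1$ such that $C'\beta\in H_n$ for all large $n$. Thus $C'\Phi(\beta)$ is a $\Z$-linear combination of numbers $\Psi_w(a/\ell^n)$ with $a\equiv1\pmod{\ell^t}$. Take for $B_w$ a positive integer divisible by $C'\Phi(\beta)$ in $\Zbar$.
\end{proof}

\begin{lem}\label{lem:nonzero}
The hypothesis of Proposition~\ref{prop:aux} holds for $w(b)=\zeta^b$, where $\zeta$ is a root of unity of order $\ell^t$.
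\end{lem}
\begin{proof}
Write $\zeta=e(j/\ell^t)$ with $\ell\nmid j$. We must find $m\equiv\pm j\pmod{\ell^t}$ with $a_m\ne0$. For an even character $\psi$ modulo $\ell^t$, put $f_\psi=\sum\psi(m)a_me(mz)$. This is a non-zero eigenform for the Hecke operators at the primes $r\nmid N\ell$, with eigenvalues $\psi(r)a_r$. By (I4) these systems of eigenvalues are distinct, so the $f_\psi$ are linearly independent. Hence $\sum_\psi\bar\psi(j)f_\psi\ne0$. This form is a multiple of $\sum_{m\equiv\pm j}a_me(mz)$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:general}}\label{sec:proof}
\subsection*{Traces}
Let $K=K_f(\mu_{2\ell(\ell-1)})$. Let $v$ be a valuation above $p\neq\ell$, let $\cK$ be the completion of $K$ at $v$, and let $Q=p^g$ be the order of its residue field. Put $t=\ord_\ell(Q-1)$, so that $\cK$ contains exactly $\ell^t$ roots of unity of $\ell$-power order. We have $t\ge1$, and $t\ge2$ if $\ell=2$. Also
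\begin{equation}\label{eq:t}
t\le\nu(p)+\ord_\ell g,\qquad g\le[K:\Q].
\end{equation}

Let $\tr\colon\cK(\mu_{\ell^\infty})\to\cK$ be the map that averages over the conjugates. The number of conjugates is a power of $\ell$, which is a unit at $v$. So $v(\tr x)\ge v(x)$. If $\eta$ is a root of unity of order $\ell^i>\ell^t$, its conjugates are the $\eta^{1+\ell^tj}$ for $j$ modulo $\ell^{i-t}$, and their sum is zero. Thus $\tr$ fixes $\mu_{\ell^t}$ and kills the rest of $\mu_{\ell^\infty}$.

\subsection*{One wild character}
Let $\chi$ be wild of conductor $q=\ell^n$, with $n\ge2t$. Let $U_n$ be the image of $U$ in $(\Z/q\Z)^\times$, and put
\[
\Sigma(\chi)=\sum_{a\in U_n}\chi(a)[a/q]^\pm .
\]
The character $\chi$ is faithful on the cyclic group $U_n$. Its values in $\mu_{\ell^t}$ are therefore taken exactly at the elements $1+b\ell^{n-t}$, with $b$ modulo $\ell^t$. Since $n\ge2t$, we have $\chi(1+b\ell^{n-t})=\zeta^b$ for a root of unity $\zeta$ of order $\ell^t$. Put $w(b)=\zeta^b$. For $a\equiv1\pmod{\ell^t}$ we obtain
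\[
\tr\bigl(\bar\chi(a)\Sigma(\chi)\bigr)=\sum_{b\bmod\ell^t}\zeta^b\Bigl[\frac{a(1+b\ell^{n-t})}q\Bigr]^\pm=\Psi_w(a/q).
\]
So all these values of $\Psi_w$ have valuation at least $v(\Sigma(\chi))$. By Proposition~\ref{prop:aux} and Lemma~\ref{lem:nonzero},
\begin{equation}\label{eq:Sigma}
v(\Sigma(\chi))\le v(B_w)\qquad\text{if }n\ge\max(2t,n_w).
\end{equation}
Orthogonality and the relation $[-x]^\pm=\pm[x]^\pm$ give
\[
\sum_{\omega}\cL(\omega\chi)=|\Delta|\,\Sigma(\chi),
\]
where $\omega$ runs over the tame characters of sign $\pm$. So one of the terms on the left has valuation at most $v(|\Delta|B_w)$.

If $\nu(p)\le s$, then \eqref{eq:t} leaves finitely many possibilities for the pair $(t,\zeta)$, independently of $p$, $v$ and $\chi$. Let $B_s$ be $|\Delta|$ times the product of the corresponding $B_w$. Let $n_s$ be the largest of the corresponding thresholds in \eqref{eq:Sigma}. This proves Theorem~\ref{thm:general}(1).

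\subsection*{All characters of one conductor}
Let $n\ge2$ and $\ell\nmid a$. Apply Fourier inversion on $(\Z/q\Z)^\times$ at $a$ and at $a+q/\ell$, and subtract. The imprimitive characters cancel, and we find
\[
\varphi(q)\Bigl(\Bigl[\frac aq+\frac1\ell\Bigr]^\pm-\Bigl[\frac aq\Bigr]^\pm\Bigr)=\sum_{\chi}\bigl(\bar\chi(a+q/\ell)-\bar\chi(a)\bigr)\cL(\chi).
\]
The sum is over the characters of conductor $q$ and sign $\pm$. The left-hand side is $\varphi(q)\Psi_w(a/q)$ for a function $w$ on $\Z/\ell\Z$ with $\hat w(1)=e(1/\ell)-1\ne0$. Since $a_1=1$, Proposition~\ref{prop:aux} applies. For $n\ge\max(2,n_w)$, the ideal generated by these $\cL(\chi)$ therefore contains $\varphi(q)B_w$. This proves Theorem~\ref{thm:general}(2), with $B=\ell(\ell-1)B_w$.

\subsection*{Conclusion}
Let $\ell\in\{2,3\}$, so that $\Delta=\{\pm1\}$. Theorem~\ref{thm:general}(1), applied to both signs, gives the inequality of Theorem~\ref{thm:main} for all $\chi$ of sufficiently large conductor. In particular these $\cL(\chi)$ are non-zero. We enlarge $B_s$ so that it is divisible by the finitely many remaining non-zero $\cL(\chi)$. This proves the inequality in general, and assertion (2).

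For each $s$, all but finitely many of the primes excluded in assertion (1) have $\nu(p)>s$. The primes with $\nu(p)>s$ have density $O(\ell^{-s})$. Letting $s$ grow gives (1). \qed

\section{Selmer groups}\label{sec:selmer}
We prove Theorem~\ref{thm:selmer}. Let $R$ be the product of $\ell$ and the conductors of $E$ and $F$, and fix $c$ as in (I5). Every character of a group $\mathrm{Gal}(F_n/\Q)$ has the form $\xi=\psi\chi$. Here $\chi$ has $\ell$-power conductor, and $\psi$ belongs to a finite set of characters of conductor prime to $\ell$. Let $g_\psi$ be the newform attached to the twist of $E$ by $\psi$. By Section~\ref{sec:proof}, applied to the $g_\psi$, only finitely many $\xi$ have $L(E,\xi,1)=0$. Choose $n_0$ such that all of them are characters of $\mathrm{Gal}(F_{n_0}/\Q)$.

Fix $s$, and let $p\nmid6Rc[F:\Q]$ be a prime with $\nu(p)\le s$. Below we discard finitely many such primes, independently of $\xi$. The degrees $[F_n:\Q]$ are prime to $p$. After extension of scalars, $\Sel_{p^\infty}(E/F_n)$ is thus the sum of its $\xi$-parts, which are the Selmer groups over $\Q$ that occur in (I6). The group over $F_{n_0}$ is the sum of the parts for the characters of $\mathrm{Gal}(F_{n_0}/\Q)$. The Tate--Shafarevich groups are quotients of the Selmer groups, and decompose in the same way. So it suffices to prove that the $\xi$-part of the Selmer group is zero whenever $L(E,\xi,1)\ne0$. By the last assertion of (I6), we may assume that the conductor $\ell^n$ of $\chi$ is large in terms of $E$, $F$, $c$ and $s$. Fix $v$ above $p$.

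\emph{The $L$-value.} The periods of $g_\psi$ are fixed non-zero algebraic multiples of periods of $E$, as one sees by comparing a non-zero twisted value of each sign. The Gauss sum of $\bar\chi$ is a unit at $v$. By Theorem~\ref{thm:main} for the forms $g_\psi$, after discarding finitely many $p$, the number $r_EL(g_\psi,\chi,1)/\Omega_E^{\pm}$ is a unit at $v$, where $\pm$ is the sign of $\xi$.

\emph{The Euler factors.} The remaining factors on the right of \eqref{eq:kato} are the square of $c-\bar\xi(c)$, the reciprocals of the Euler factors of $L(g_\psi,\chi,1)$ at the primes $r\mid R$ with $r\ne\ell$, and
\[
p^{-1}\bigl(p-a_p(E)\xi(p)+\xi(p)^2\bigr).
\]
Leave aside $p^{-1}$, and multiply $c-\bar\xi(c)$ by $\xi(c)$. Then each factor is a polynomial of degree at most two in $\chi(r)$, where $r$ is $c$, a prime divisor of $R$ other than $\ell$, or $p$. Its coefficients are $v$-integral and lie in a fixed number field, and one of them is a unit. So the factor is a unit at $v$, unless the reduction of $\chi(r)$ has degree at most $D$ over $\F_p$, where $D$ depends only on $E$ and $F$. In that case the order of $\chi(r)^2$, which is a power of $\ell$, divides $\ell^sD!$. But this order is $\ell^{n-\ord_\ell(r^2-1)}$, and $\ord_\ell(r^2-1)$ is bounded in terms of $R$, $c$ and $s$. For large $n$ this is impossible. It follows that the coefficient of $\omega_E$ in \eqref{eq:kato} has valuation exactly $-1$.

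\emph{The local index.} Let $k_0/\Q_p$ be a finite unramified extension. The logarithm of the formal group of $E$ over $k_0$ has image $p\cO_{k_0}$. The local Tate pairing is the trace of the product of $\exp^*$ and the logarithm, and it is integral. Hence
\[
\exp^*H^1(k_0,T_pE)\subset p^{-1}\cO_{k_0}\,\omega_E .
\]
We apply this to the completions of $\Q(\mu_m)$ above $p$, where $m$ is the conductor of $\xi$. If $z_\xi$ were divisible by a uniformizer of $\cO$ in $H^1(\Q_p,T_\xi)/H^1_f(\Q_p,T_\xi)$, the coefficient of $\omega_E$ in \eqref{eq:kato} would have valuation greater than $-1$. So $z_\xi$ generates this module, and the $\xi$-part of the Selmer group is zero by (I6).

The integer $n_0$ does not depend on $s$. Let $\mathcal P$ be the union over $s$ of the sets of primes that were not discarded. It has density one, as in Section~\ref{sec:proof}. \qed

\section{Remarks}
For a prescribed tame character and $\ell\ge5$, the size of the symbols gives a weaker bound. The argument is of the kind used in \cite{Cha24} for $p=\ell$.

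\begin{prop}\label{prop:log}
Let $\ell$ be any prime and $v$ a valuation above $p\ne\ell$. If $\chi$ has conductor $\ell^n$ with $n\ge2$ and $\cL(\chi)\ne0$, then $v(\cL(\chi))=O(\log n)$. The implied constant depends on $f$, $\Omega^\pm$, $\ell$ and $p$.
\end{prop}
\begin{proof}
Use the notation of Section~\ref{sec:proof}. Let $W\subset(\Z/q\Z)^\times$ be the subgroup on which $\chi$ takes values in $\cK$. It has at most $|\Delta|\ell^t$ elements. Put
\[
\beta_a=\tr\bigl(\bar\chi(a)\cL(\chi)\bigr)=\sum_{y\in W}\chi(y)[ay/q]^\pm .
\]
Since $\cL(\chi)$ is the sum of $\chi(a)\beta_a$ over the cosets of $W$, some $\beta_a$ is non-zero. It is an integer of the fixed field $K(\mu_{\ell^t})$, and by (I1) all its conjugates are $O(n)$. Taking the norm to $\Q$ gives $v(\cL(\chi))\le v(\beta_a)=O(\log n)$.
\end{proof}

\begin{rem}[What is not covered]\label{rem:not}
For $\ell\ge5$ and a prescribed tame character, the trace $\beta_a$ involves the geodesics ending at $\eta a/q$ for all $\eta\in\Delta/\{\pm1\}$. An operation that moves one of their midpoints by a bounded distance does not control the others, and the proof of Proposition~\ref{prop:upper} fails. Theorem~\ref{thm:index} bounds the index of $H_n$ but does not identify its prime divisors. This is why we cannot decide whether a given non-Eisenstein prime is exceptional in Theorem~\ref{thm:main}. Finally, the proof uses unitary characters close to the trivial one, and so it is confined to weight two.
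\end{rem}

\end{document}
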